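\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\Inv}{\mathsf{Inv}}
\newcommand{\Dist}{\mathsf{Dist}}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tT}{\widetilde T}

\begin{document}
\title{Limitations on Pseudorandom Generation from One-Way Functions:
A Nearly Quadratic Number of Calls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how often a pseudorandom generator must call the one-way function
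from which it is built. We show that every fully black-box construction from
an arbitrary one-way function on $n$ bits makes $\Omega(n^2/\log^8 n)$ calls.
This holds for one bit of stretch, any polynomial seed length, and adaptive
calls. The previous bound was $\Omega(n/\log n)$ (Holenstein and Sinha, FOCS
2012), which is tight for regular functions. Up to logarithmic factors, the
quadratic cost of entropy flattening (Chen, G\"o\"os, Vadhan, and Zhang, CCC
2018) is therefore paid by every such construction, whether or not it
flattens. The best known constructions make $\widetilde O(n^3)$ calls.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

One call to a one-way permutation suffices to generate a pseudorandom
bit~\cite{GL89}. A regular one-way function, whose images all have equally
many preimages, can take its place at a cost of about $n/\log n$
calls~\cite{GKL93}. An arbitrary one-way function also suffices, by the
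theorem of H{\aa}stad, Impagliazzo, Levin, and Luby~\cite{HILL99}. Here the
cost is far higher. The constructions of Haitner, Reingold, and
Vadhan~\cite{HRV13}, Vadhan and Zheng~\cite{VZ12}, and Mazor and
Pass~\cite{MP23} make $\widetilde O(n^3)$ calls.

In this work we show that nearly $n^2$ calls are necessary.

Holenstein and Sinha~\cite{HS12} ask for the minimum number of calls and prove
a lower bound of $\Omega(n/\log n)$. Their hard functions are regular, so no
argument using those functions can do better. A stronger bound has to account
for the variation in preimage sizes.

Known constructions handle this variation by \emph{flattening}: they take
about $n^2$ independent copies, so that fluctuations in entropy become smaller
than the gain from one-wayness. Chen, G\"o\"os, Vadhan, and
Zhang~\cite{CGVZ18} prove that black-box flattening needs $\Omega(n^2)$
queries, and present this as a step toward a lower bound for generators. Their
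theorem leaves open whether a generator can avoid the quadratic cost by some
other route.

\subsection{Our Results}

A construction is \emph{fully black-box}~\cite{RTV04} if the generator uses
the function only as an oracle, and its security reduction uses the function
and the distinguisher only as oracles.

\begin{theorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:bb}, informal]
Every fully black-box construction of a pseudorandom generator from a one-way
function $f\colon\zo^n\to\zo^n$ makes $\Omega(n^2/\log^8 n)$ calls to $f$.
\end{theorem}

The generator and the reduction may be computationally unbounded. As in the
main theorem of~\cite{HS12}, they use $f$ at a single input length, and the
reduction has no advice that depends on the oracles. We do not close the
remaining gap of about $n$ to the upper bound, and we have not optimized the
power of the logarithm.

\paragraph{The hard function (Section~\ref{sec:world}).}
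We call output strings \emph{labels}. Each label in the range receives a
random probability, whose logarithm has a geometric tail of scale
$L=\Theta(n/\log n)$. For every input we publish a polynomially long list of
candidate labels. The value of $f$ is a hidden member of that list.

\paragraph{A distinguisher that does not help to invert
(Section~\ref{sec:safe}).}
On input $w$, the distinguisher counts executions of the generator that
output $w$. This count could reveal the preimages of a label $u$ if many
executions would output $w$ were one of their queries answered by $u$. We
discount executions that rely on such a label.

The difficulty is that the discount depends on $f$, and could itself leak. We
compute it using only collections of executions in which each label is rare,
or is checked against the public lists only, or occurs at one of a few
candidate inputs. Such collections are insensitive to the preimages of any one
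label. A pinning argument shows that they detect every large collection of
\emph{admissible} executions.

\paragraph{Accepting the generator (Section~\ref{sec:accept}).}
Suppose the generator makes $r$ calls. If its output nearly determined more
than $D=\widetilde O(r/n)$ labels without determining their preimages, then a
more compressing $f$ would break it directly. Otherwise, we use the random
label probabilities to show that honest executions are admissible and that
only $\widetilde O(D)$ of their labels need to be exempted from discounting.
All losses in the argument are of the form $2^{\widetilde O(D)}$, against a
margin of $2^{\Omega(L)}$. The margin wins until $r$ is nearly $n^2$.

\subsection{Further Related Work}

Gennaro, Gertner, Katz, and Trevisan~\cite{GGKT05} show that a stretch of $t$
bits needs $\Omega(t/\log n)$ calls, even to a permutation. Viola~\cite{Vio05}
and Miles and Viola~\cite{MV11} limit the stretch of restricted nonadaptive
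constructions. These bounds concern large stretch, whereas ours concerns the
first bit. Alon, Dinur, and Venkitasubramaniam~\cite{ADV26} study the
analogous question for pseudorandom functions built from generators.

The closest work is~\cite{HS12}. From it we take the use of highly compressing
functions, and of an oracle that withholds unsafe answers. Such oracles go
back to Simon~\cite{Sim98}, and their analysis through small changes to $f$
appears in Haitner and Holenstein~\cite{HH09}. Limiting the contribution of
each label resembles the Lipschitz extensions used in differential
privacy~\cite{KNRS13}. Fixing heavy labels resembles presampling~\cite{Unr07}.

We analyze honest executions by planting, as in~\cite{AC08}. Our bounds on
near-ties follow the isolation lemma of Mulmuley, Vazirani, and
Vazirani~\cite{MVV87}. Lemma~\ref{lem:admissible} plays an encoding argument
against a spread distribution, in the manner of~\cite{ALWZ21,FKNP21}. None of
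these results is assumed below.

\section{Preliminaries}

Logarithms have base two. For a set $S$ we write $S+y$ and $S-y$ for
$S\cup\{y\}$ and $S\setminus\{y\}$, and $\one_S$ for its indicator vector.
Throughout, $n$ is sufficiently large.

\subsection{Basic Probability}

\begin{fact}[Upper tail]\label{fact:tail}
A sum of independent $[0,1]$-valued random variables with total mean at most
$1$ exceeds $a$ with probability at most $3\cdot2^{-a}$.
\end{fact}
\begin{proof}
Use $2^z\le1+z$ on $[0,1]$ and Markov's inequality.
\end{proof}

\begin{fact}[Size biasing]\label{fact:bias}
For each index $j$, let $a_j,b_j\ge0$ be determined by some information
$\mathcal I_j$, and let $H_j$ be an event with
$\Pr[H_j\mid\mathcal I_j]\le b_j$. For every $A>0$,
\[
\Pr[\exists j:\ H_j\text{ holds and }a_j>Ab_j]\le\frac1A\sum_j\E a_j.
\]
\end{fact}
\begin{proof}
The $j$th event has probability at most
$\E[b_j\one[a_j>Ab_j]]\le\E a_j/A$.
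\end{proof}

For a positive integer $L$, an integer $t\ge0$ is \emph{$L$-geometric} if
$\Pr[t\ge z]=2^{-z/L}$ for all integers $z\ge0$. For such $z$,
\begin{equation}\label{eq:geom}
\Pr[t\ge z+L]=\tfrac12\Pr[t\ge z],\qquad \Pr[t=z+L]=\tfrac12\Pr[t=z].
\end{equation}

\subsection{Black-Box Constructions}

An \emph{$r$-call generator} is a deterministic oracle algorithm
$G^f\colon\zo^k\to\zo^{k+1}$ making at most $r$ queries to
$f\colon\zo^n\to\zo^n$. Longer outputs can be truncated. The \emph{advantage}
of $\Dist\colon\zo^{k+1}\to\zo$ is
$\Pr_v[\Dist(G^f(v))=1]-\Pr_w[\Dist(w)=1]$. An algorithm \emph{inverts} $f$
when, given $f(x)$ for uniform $x$, it returns any preimage.

\begin{definition}[Fully black-box construction]\label{def:bb}
A fully black-box construction is a family of generators with
$k\le\mathrm{poly}(n)$ that has the following property. For every constant
$a$ there are a constant $C$ and an oracle algorithm $\Inv$ making at most
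$n^C$ queries such that, for all large $n$, all $f$, and all $\Dist$ with
advantage at least $n^{-a}$, the algorithm $\Inv^{f,\Dist}$ inverts $f$ with
probability greater than $n^{-C}$.
\end{definition}

By adding dummy queries, we may assume that $G$ always makes exactly $r$
distinct queries. A \emph{transcript} is a tuple $e=(v,y_1,\dots,y_r)$ of a
seed and $r$ \emph{distinct} labels. Running $G(v)$ with these answers
determines queries $x_1,\dots,x_r$ and an output. The \emph{pairs} of $e$ are
the $(x_i,y_i)$, and $\lab(e)=\{y_1,\dots,y_r\}$. There are at most
$2^{k+rn}$ transcripts.

\section{An Irregular One-Way Function}\label{sec:world}

\begin{theorem}[Lower bound on the number of calls]\label{thm:main}
For every $C\ge1$ there is $c>0$ such that the following holds for all large
$n$. Let $G$ have seed length $k\le n^C$ and make at most $cn^2/\log^8n$
calls. Let $\Inv$ be a randomized oracle algorithm making at most $n^C$
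queries. Then there are $f$ and $\Dist$ such that $\Dist$ has advantage at
least $n^{-3}$, while $\Inv^{f,\Dist}$ inverts $f$ with probability at most
$n^{-C}$.
\end{theorem}

The proof occupies Sections~\ref{sec:world}--\ref{sec:accept}. Pad $G$ to
exactly $r=\lfloor cn^2/\log^8n\rfloor$ calls. We use the polynomially bounded
or inverse-polynomial parameters
\begin{gather*}
\lambda=2n,\qquad \eta=n^{-2C-6},\qquad B=k+(r+1)n+r,\\
\Gamma=\frac{3B^2}{\eta},\qquad
\delta=\frac{\eta^2}{2r^2\lambda\Gamma},\qquad K=\frac{2\lambda}{\delta},
\end{gather*}
and the scales
\begin{gather*}
\ell=\lceil\log n\rceil,\qquad g=\lfloor n/8\rfloor,\qquad
L=\lfloor g/(3\ell)\rfloor,\qquad \xi=L/40,\\
D=\lceil 20r\log K/g\rceil,\qquad p=2^{25}\ell^5D.
\end{gather*}
We have $\log K=O(\ell)$ and $p=O(cn/\ell^2)$, with constants depending only
on $C$. Also $D\to\infty$. Choose $c$ so small that
\begin{equation}\label{eq:slack}
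(rK)^{20p}\le2^{\xi}.
\end{equation}
This inequality absorbs the union bounds and counting losses below.

\subsection{Weights and Clocks}

Fix $s\in\{3g,4g\}$. Let $\nu$ be the law of $\min(t,g)$ for an
$L$-geometric $t$. A \emph{world} is sampled in two steps.
\begin{enumerate}
\item Each label $y\in\zo^n$ independently gets a \emph{weight} $W(y)$. For
$0\le a\le g$, it equals $2^{a-s}$ with probability $\nu(a)2^{s-a-n}$.
Otherwise it is zero.
\item Each pair $(x,y)$ independently gets an exponential \emph{clock}
$\tau(x,y)$ of rate $W(y)$. A clock of rate zero is infinite.
\end{enumerate}
Thus $\E W(y)=2^{-n}$ and $W(y)\le2^{-2g}$.

A pair is \emph{listed} if its clock is at most $K$, and \emph{early} if its
clock is at most $\lambda$. For a set $U$ of labels and $y\notin U$, the pair
$(x,y)$ is \emph{$U$-true} if it is early and has the smallest clock among the
pairs $(x,y')$ with $y'\notin U$. It is \emph{true} if it is
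$\emptyset$-true. Set $f(x)=y$ when $(x,y)$ is true, and $f(x)=0^n$ if $x$
has no early pair. Write
\[
q(y)=KW(y),\qquad q(S)=\prod_{y\in S}q(y).
\]

\begin{fact}[Typical worlds]\label{fact:typical}
With probability $1-2^{-\Omega(n)}$, all of the following hold:
\begin{enumerate}
\item[(T1)] $|\sum_yW(y)-1|\le2^{-g/2}$;
\item[(T2)] every $x$ has an early pair and at least $(1-1/r)K$ listed pairs;
\item[(T3)] every $y$ has at most $2\lambda2^nW(y)$ early pairs.
\end{enumerate}
\end{fact}
\begin{proof}
The sum in (T1) has mean $1$ and variance at most $2^{-2g}$. Given (T1), a
fixed $x$ has no early pair with probability $\exp(-(2-o(1))n)$. The other
claims follow from Chernoff and union bounds, because $K\ge16nr^2$ and every
nonzero weight is at least $2^{-n/2}$.
\end{proof}

Given the weights, a pair $(x,y)$ is listed with probability at most $KW(y)$
and early with probability at most $\lambda W(y)$. Under (T1) and for
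$|U|\le r$, it is $U$-true with probability at most
$(1+2^{-\Omega(n)})W(y)$. Events at distinct inputs are conditionally
independent. We combine these bounds with the next fact.

\begin{fact}[First moment]\label{fact:moment}
If random variables $X_e\ge0$ satisfy
$\E[X_e\mid W]\le A\prod_{y\in\lab(e)}W(y)$ for every transcript $e$, then
$\E\sum_eX_e\le2^kA$.
\end{fact}
\begin{proof}
The labels of a transcript are distinct, so the product has mean $2^{-rn}$.
\end{proof}

\subsection{Planting an Execution}

The \emph{honest experiment} samples a world and a uniform seed, and runs
$G^f$. The \emph{planted experiment} samples the execution first.
\begin{enumerate}
\item Choose $e^*=(v,y_1,\dots,y_r)$ uniformly, aborting if two labels
coincide. Its labels and pairs are called \emph{planted}. Let $w^*$ be its
output.
\item For each planted $y$, draw an independent $L$-geometric $t_y$ and set
$W(y)=2^{\min(t_y,g)-s}$. Draw the other weights as before.
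\item Draw independent rate-one exponentials $\tau_i$ and set
$\tau(x_i,y_i)=\tau_i$. For $y\ne y_i$, let $\tau(x_i,y)$ be $\tau_i$ plus a
fresh exponential of rate $W(y)$. Draw the other clocks as before.
\end{enumerate}

\begin{lemma}[Planting]\label{lem:plant}
The laws of the world and seed in the two experiments are at total variation
distance $2^{-\Omega(n)}$.
\end{lemma}
\begin{proof}
In the planted experiment, with probability $1-2^{-\Omega(n)}$, the labels are
distinct, (T1) holds, and all $\tau_i\le\lambda$. On such outcomes, the honest
density of $(W,e^*,\tau_1,\dots,\tau_r)$ is
\[
2^{-k}\Pr[W]\prod_iW(y_i)\exp\Bigl(-\tau_i\sum_yW(y)\Bigr),
\]
where $\Pr[W]$ is the probability of the weights in an ordinary world. A
planted weight has density $2^nW(y_i)$ relative to an ordinary one. Hence the
planted density is the same expression with $\sum_yW(y)$ replaced by $1$. The
ratio is $\exp(\pm r\lambda2^{-g/2})$. By memorylessness, the remaining clocks
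have the same conditional law in both experiments.
\end{proof}

\section{Distinguishers That Do Not Help to Invert}\label{sec:safe}

We specify a distinguisher by an \emph{acceptance function}
$\alpha\colon\zo^{k+1}\to[0,1]$ that depends on the world. Draw independent
uniform $\rho_w\in[0,1]$ and set $\Dist(w)=\one[\rho_w<\alpha(w)]$.

\begin{proposition}[One-wayness]\label{prop:safe}
Suppose that $\alpha$ is given by Definition~\ref{def:dist} below, or that it
depends only on the weights and the set of listed pairs. Then
$\Inv^{f,\Dist}$ inverts $f$ with probability $O(n^{-C-5})$, on average over
the world and the $\rho_w$.
\end{proposition}

\subsection{Verifying Pairs}

Fix an output $w$ and a label $u$ of positive weight. We usually suppress both
in the notation. For sets of labels $I\subseteq\Pi$ with $u\notin\Pi$, define
\[
Z(\Pi,I)=q(I+u)\cdot\#\left\{e:\begin{array}{l}
e\text{ outputs }w,\ \ \lab(e)\supseteq\Pi+u,\text{ and all}\\
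\text{pairs of $e$ with labels outside $I+u$ are listed}
\end{array}\right\}.
\]
Put $Z(\Pi)=Z(\Pi,\emptyset)$, which is nonincreasing in $\Pi$. For $y\in I$,
let $Z(\Pi,I;x,y)$ be the contribution of the transcripts that contain
$(x,y)$. If $W(y)>0$, then
\begin{equation}\label{eq:unfake}
Z(\Pi,I-y)=\frac1{q(y)}\sum_{x:\,(x,y)\text{ listed}}Z(\Pi,I;x,y).
\end{equation}

\begin{definition}[Verified and tested pairs]\label{def:verify}
For $y\notin\Pi+u$, the set $\Pi$ \emph{verifies} $(x,y)$ if there are
$I\subseteq\Pi'\subseteq\Pi$ with $|\Pi'|\le2p$ such that
\[
Z(\Pi'+y,I+y;x,y)>2^\xi q(y)\,Z(\Pi'+y,I+y).
\]
Let $e$ have output $w$ and $u\in\lab(e)$. It \emph{tests $(x,y)$ at $u$} if
$\lab(e)\setminus\{u,y\}$ verifies $(x,y)$. A set $\Pi\subseteq\lab(e)-u$
\emph{covers} a label $y\in\lab(e)-u$ if $y\in\Pi$ or $\Pi$ verifies the pair
of $e$ with label $y$.
\end{definition}

Verification and covering are monotone in $\Pi$. Each choice of $(u,\Pi',I)$
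accounts for at most $2^{-\xi}/q(y)$ inputs $x$. So for fixed $e$ and $y$, the
number of $x$ such that $e$ tests $(x,y)$ at some $u$ is at most
\begin{equation}\label{eq:few}
r(2r+1)^{2p}\,2^{-\xi}/q(y)\le1/q(y).
\end{equation}
This set of inputs does not depend on any clock with label $y$.

Admissibility is defined by a game. An opponent repeatedly presents many
uncovered labels, and we must pin some of them, using at most $p$ pins in all.

\begin{definition}[Admissible transcripts]\label{def:adm}
Let $e$ have output $w$ and $u\in\lab(e)$. By downward induction on size, call
$\Pi\subseteq\lab(e)-u$ \emph{winning} if $|\Pi|\le p$ and at least one of the
following holds:
\begin{enumerate}
\item $Z(\Pi)<2^{-n}$;
\item for every set $N\subseteq\lab(e)-u$ of more than $p$ labels, none
covered by $\Pi$, there is a nonempty $\Pi'\subseteq N$ such that
$\Pi\cup\Pi'$ is winning.
\end{enumerate}
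The transcript $e$ is \emph{admissible at $u$} if $\emptyset$ is winning.
\end{definition}

Tests and admissibility depend only on the weights and the set of listed
pairs.

\subsection{The Distinguisher}

Fix parameters $\theta\ge1$ and $p_0\in\{0,p\}$. For $y\ne u$, let
$\omega_u(x,y)$ be $1$ if $(x,y)$ is $\{u\}$-true, $1/(r\lambda)$ if it is
early but not $\{u\}$-true, and $0$ otherwise.

A \emph{$u$-term} is a pair $(e',P)$ where $e'$ outputs $w$,
$u\in\lab(e')$, $P\subseteq\lab(e')-u$, and $|P|\le3p$. Its \emph{mass} is
\[
m_u(e',P)=\prod_{(x,y)\in e':\ y\in P}\one[(x,y)\text{ listed}]
\prod_{(x,y)\in e':\ y\notin P+u}\omega_u(x,y).
\]
A \emph{packing} is a function $0\le\varphi\le m_u$ on $u$-terms whose total
$|\varphi|$ is positive.

Let $e$ have output $w$ and $u\in\lab(e)$. Relative to $e$, the term $(e',P)$
\emph{relies on} $y$ if $y\in\lab(e')\setminus(P+u)$ and the pair of $e'$ with
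label $y$ is not tested by $e$ at $u$. Let $\sigma_e(\varphi)$ be the largest
fraction of $|\varphi|$ on terms that rely on a single label. Define
\begin{gather*}
V_u(e)=\max_\varphi\ |\varphi|\exp(-\Gamma\sigma_e(\varphi)),\qquad
b_u=\frac{2^{-\xi}\theta}{q(u)},\\
c_u(e)=\one[e\text{ is admissible at }u]\cdot\min\{1,\ b_u/V_u(e)\}.
\end{gather*}
If there is no packing, then $V_u(e)=0$ and the minimum is $1$. Note that
$b_u\ge1$, and that $c_u(e)$ does not depend on any clock with label $u$.

\begin{definition}[The acceptance function]\label{def:dist}
Let $e$ output $w$, and let $P\subseteq\lab(e)$ have size at most $p_0$. If
the pairs of $e$ with labels in $P$ are listed and all its other pairs are
true, put
\[
a(e,P)=\min_{u\in\lab(e)\setminus P}c_u(e).
\]
Otherwise put $a(e,P)=0$. Set
$\alpha(w)=\min\{1,\ \theta^{-1}\sum_{e,P}a(e,P)\}$.
\end{definition}

The next lemma holds in every world. Let $\mathcal E_u$ consist of the
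transcripts with output $w$ that contain the label $u$, and whose other pairs
are all listed and, with at most $p$ exceptions, $\{u\}$-true.

\begin{lemma}[Pinning]\label{lem:pin}
$(r+1)^p\sum_{e\in\mathcal E_u}c_u(e)\le\theta/q(u)$.
\end{lemma}
\begin{proof}
Write $c_u(\mathcal A)=\sum_{e\in\mathcal A}c_u(e)$, and measure fractions by
this weight. By \eqref{eq:slack}, it suffices to rule out
$c_u(\mathcal E_u)>6(8r\Gamma)^pb_u$. Suppose this inequality holds.

We maintain a set $\Pi$ and a family $\mathcal A\subseteq\mathcal E_u$ such
that $\Pi$ is winning for every member of $\mathcal A$, and
\[
c_u(\mathcal A)\ge(8r\Gamma)^{-|\Pi|}c_u(\mathcal E_u).
\]
Start with $\Pi=\emptyset$ and the admissible members of $\mathcal E_u$. At
every stage $|\Pi|\le p$, so $c_u(\mathcal A)>6b_u$. In particular,
$Z(\Pi)\ge q(u)|\mathcal A|\ge2^{-n}$.

Let $H$ be the set of labels other than $u$ that occur in at least a
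$1/(2\Gamma)$ fraction of $\mathcal A$. Then $|H|\le2r\Gamma$. Let $N(e)$ be
the set of labels of $e$ that lie in $H$ and are not covered by $\Pi$.

Suppose at least half of $\mathcal A$ has $|N(e)|>p$. Each such $e$ has a
nonempty $\Pi'(e)\subseteq H$ for which $\Pi\cup\Pi'(e)$ is winning. Since
$\sum_{\emptyset\ne\Pi'\subseteq H}(4r\Gamma)^{-|\Pi'|}\le1$, some $\Pi'$ is
chosen by at least a $(4r\Gamma)^{-|\Pi'|}$ fraction of them. Restrict
$\mathcal A$ to these transcripts and add $\Pi'$ to $\Pi$. The invariant is
preserved.

After at most $p$ steps we obtain a subfamily $\mathcal A'$ with
$c_u(\mathcal A')>3b_u$ on which $|N(e)|\le p$. Let $e_0$ maximize $c_u$ on
$\mathcal A'$. For $e\in\mathcal A'$, let $P(e)$ consist of $\Pi$, $N(e)$, and
the labels other than $u$ whose pairs are not $\{u\}$-true. The term
$(e,P(e))$ has mass $1$, so $\varphi(e,P(e))=c_u(e)/c_u(e_0)$ defines a
packing.

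A pair verified by $\Pi$ is tested by $e_0$. Thus, relative to $e_0$, these
terms rely only on labels outside $H$, and $\sigma_{e_0}(\varphi)\le1/\Gamma$.
It follows that $V_u(e_0)\ge|\varphi|/3>b_u/c_u(e_0)$, which contradicts the
definition of $c_u(e_0)$.
\end{proof}

\subsection{Insensitivity to One Label}

Fix a label $y$ of positive weight. Its \emph{view} consists of the weights,
the set of listed pairs, and all clocks with other labels. Let
$X=\{x:(x,y)\text{ is early}\}$. Given the view, inputs belong to $X$
independently. An input with $(x,y)$ unlisted never belongs to $X$, and any
other does with probability
\[
\frac{1-\exp(-\lambda W(y))}{1-\exp(-KW(y))}\le\delta.
\]
The \emph{reference world} replaces every clock $\tau(x,y)\le K$ by $K$. It
has the same listed pairs. We mark its quantities by $\circ$; they are
determined by the view.

Define
\[
A_w(x)=(r+1)^p\sum_{e\in\mathcal E_y:\ (x,y)\in e}c_y(e).
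\]
Call the view \emph{good} if every transcript tests at most $2B$ listed pairs
with label $y$, and for every $w$,
\begin{equation}\label{eq:good}
\sum_{x:\,(x,y)\text{ listed}}\min\{1,A_w(x)/\theta\}\le2B.
\end{equation}
Neither the tested inputs nor $A_w$ depend on the clocks with label $y$. By
\eqref{eq:few} and Lemma~\ref{lem:pin}, each of these sums has mean at most
$1$ over those clocks. Over all $y$ there are at most $2^{B+1}$ sums. By
Fact~\ref{fact:tail}, all views are good with probability $1-2^{-\Omega(n)}$.

\begin{lemma}[Insensitivity]\label{lem:insensitive}
Given a good view, $\E|\alpha(w)-\alpha^\circ(w)|=O(\eta)$ for every $w$.
\end{lemma}
\begin{proof}
First consider the summands $a(e,P)$ with $y\in\lab(e)\setminus P$. They
vanish in the reference world, and their total in the actual world is at most
$\sum_{x\in X}A_w(x)$. By \eqref{eq:good}, their expected effect on
$\alpha(w)$ is at most $2B\delta\le\eta$.

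For every other summand we show that
\begin{equation}\label{eq:relative}
\E|a(e,P)-a^\circ(e,P)|\le O(\eta)\,a^\circ(e,P).
\end{equation}
This suffices, since
$|\min\{1,z/\theta\}-\min\{1,z^\circ/\theta\}|\le|z-z^\circ|/z^\circ$ for
$z\ge0$ and $z^\circ>0$.

A true pair whose label is not $y$ is also true in the reference world. Thus
$a^\circ(e,P)=0$ implies $a(e,P)=0$. Assume $a^\circ(e,P)>0$. The pairs of $e$
outside $P$ are then true except with probability $r\delta\le\eta$. It remains
to compare $\bar c=\min_{u\in\lab(e)\setminus P}c_u(e)$ with $\bar c^\circ$.

\emph{Lower bound.} Except with probability $2B\delta\le\eta$, no pair with
label $y$ that is tested by $e$ is early. Assume this, and let
$V_u(e)\ge b_u\ge1$. Take an optimal packing $\varphi$ and put
$\sigma=\sigma_e(\varphi)$. There are at most $2^B$ terms, so
$\sigma\le B/\Gamma$. Every term $(e',P')$ of positive mass with
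$y\in\lab(e')\setminus P'$ relies on $y$. Deleting these terms removes at most
a $\sigma$ fraction of $\varphi$, and leaves a packing in the reference world.
Therefore
\[
V_u^\circ(e)\ge(1-\sigma)\exp(-2\Gamma\sigma^2)V_u(e)\ge(1-\eta)V_u(e).
\]
Labels with $V_u(e)<b_u$ have $c_u(e)=1$. Hence
$\bar c\ge(1-\eta)\bar c^\circ$.

\emph{Upper bound.} We claim $\E\bar c\le(1+O(\eta))\bar c^\circ$. This is
clear if $\bar c^\circ=1$. Otherwise $\bar c^\circ=b_u/V_u^\circ(e)$ for some
$u$, with an optimal packing $\varphi^\circ$. Put $\varepsilon=\eta/\Gamma$.
Let $j_0$ be the least integer such that the terms with at most $j_0$ queries
in $X$ carry at least a $1-\varepsilon$ fraction of $\varphi^\circ$. Markov's
inequality gives $\Pr[j_0\ge j]\le(r\delta)^j/\varepsilon$ for $j\ge1$.

We have $\omega_u\ge\omega_u^\circ/(r\lambda)$ everywhere, and
$\omega_u=\omega_u^\circ$ at inputs outside $X$. So restricting
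$\varphi^\circ$ to these terms and dividing by $(r\lambda)^{j_0}$ gives a
packing in the actual world. Thus
\[
V_u(e)\ge(r\lambda)^{-j_0}(1-\varepsilon)\exp(-2\Gamma\varepsilon)
V_u^\circ(e).
\]
The claim follows from
$\E(r\lambda)^{j_0}\le1+\varepsilon^{-1}\sum_{j\ge1}(r^2\lambda\delta)^j
\le1+\eta$.

Writing $|a-a^\circ|=(a-a^\circ)+2\max\{0,a^\circ-a\}$, the two bounds give
\eqref{eq:relative}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:safe}]
If $\alpha$ depends only on the weights and listed pairs, then
$\alpha=\alpha^\circ$ and we regard every view as good.

Fix $y$, a good view, and the coins of $\Inv$. Run $\Inv(y)$ with the
reference oracles and the same $\rho_w$. Its queries and output are
independent of the actual clocks with label $y$. The functions $f$ and
$f^\circ$ differ only on $X$, so a query to $f$ has a different actual answer
with probability at most $\delta$. By Lemma~\ref{lem:insensitive}, a new query
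to $\Dist$ has a different actual answer with probability $O(\eta)$. Hence the
actual run outputs an element of $X$ with probability $O(n^C\eta)$.

In a typical world, every preimage of $y$ lies in $X$, and $y$ is the
challenge with probability at most $2\lambda W(y)$. Summing over $y$ and using
$\E\sum_yW(y)=1$ bounds the success probability by
$O(\lambda n^C\eta)+2^{-\Omega(n)}=O(n^{-C-5})$.
\end{proof}

\section{Distinguishing the Generator from Uniform}\label{sec:accept}

\begin{proposition}[Advantage]\label{prop:adv}
For some $s\in\{3g,4g\}$ and some acceptance function allowed by
Proposition~\ref{prop:safe}, the expected advantage of $\Dist$ is at least
$2n^{-3}$.
\end{proposition}

We work in the planted experiment, and pass to the honest one by
Lemma~\ref{lem:plant}. A clock is \emph{spare} if its label is planted but its
pair is not. Given everything else, spare clocks are independent, and one with
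label $y$ is at most $K$ with probability at most $q(y)$.

Let $S$ be a set of planted labels. A transcript is \emph{$S$-consistent} if
it outputs $w^*$, contains all labels of $S$, and each of its pairs with label
outside $S$ is either a planted pair or a listed pair with an unplanted label.
It is \emph{strongly} $S$-consistent if, moreover, each of its pairs $(x,y)$
with an unplanted label is $\lab(e^*)$-true and has
$x\notin\{x_i:y_i\notin S\}$. Define
\begin{align*}
\tZ(S)&=q(S)\cdot\#\{S\text{-consistent transcripts}\},\\
\tT(S)&=q(S)\cdot\#\{\text{strongly }S\text{-consistent transcripts}\}.
\end{align*}
For a planted $u$ and $\Pi,S\subseteq\lab(e^*)-u$, let $\tZ(\Pi,S)$ be the
contribution to $\tZ(S+u)$ of the transcripts that contain all labels of
$\Pi$.

In these three quantities we use $t_y$ in place of $\min(t_y,g)$. The two
agree for all planted labels except with probability $r2^{-g/L}\le1/n$. The
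transcript counts depend neither on $t$ nor on the spare clocks. Thus each
logarithm is a term independent of $t$, plus the sum of $t_y$ over $S$ (over
$S+u$ in the last case).

\subsection{Few Labels Can Be Exposed}

\begin{lemma}[Exposure bound]\label{lem:expose}
Either Proposition~\ref{prop:adv} holds with $s=3g$, or for $s=4g$, with
probability at least $0.99-o(1)$,
\begin{equation}\label{eq:expose}
\tZ(S)\le2^{g(D/4-|S|)}\qquad\text{for all }S\subseteq\lab(e^*).
\end{equation}
\end{lemma}
\begin{proof}
For a set $S$ of labels and a set $Q$ of pairs with labels outside $S$, put
\[
\mathrm{val}_w(S,Q)=q(S)\,2^{-n(r-|S|-|Q|)}\cdot
\#\{e:e\text{ outputs }w\text{ and contains $S$ and $Q$}\}.
\]
Let $\alpha(w)=1$ if $\mathrm{val}_w(S,Q)\ge n(3K)^r$ for some $S$ and some
set $Q$ of listed pairs, and let $\alpha(w)=0$ otherwise. This depends only on
the weights and listed pairs. The expected sum of $\mathrm{val}_w(S,Q)$ over
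all $w$, $S$, and listed $Q$ is at most $2^k(1+2K)^r$. So a uniform $w$ is
accepted with probability at most $1/n$.

Consider the event that some planted $S$ and $Q$ have
$\mathrm{val}_{w^*}(S,Q)\ge n(3K)^r$ when $s=3g$. It depends only on
$(e^*,t)$. If its probability is at least $0.01$, then $\alpha$ has expected
advantage at least $0.01-o(1)$, and we are done.

Otherwise take $s=4g$, which divides each planted weight by $2^g$. With
probability at least $0.99$, all planted $S,Q$ have
$\mathrm{val}_{w^*}(S,Q)\le n(3K)^r2^{-g|S|}$. Given $e^*$, $t$, and the
$\tau_i$, pairs with distinct unplanted labels are listed independently, each
with probability at most $K2^{-n}$. Hence, when all $t_y\le g$,
\[
\E[\tZ(S)\mid e^*,t]\le K^r\sum_{Q\text{ planted}}\mathrm{val}_{w^*}(S,Q).
\]
By Markov's inequality and a union bound over $S$, except with further
probability $1/n$ we have
$\tZ(S)\le n^24^rK^r(3K)^r2^{-g|S|}\le K^{5r}2^{-g|S|}$ for all $S$. Finally,
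$K^{5r}\le2^{gD/4}$.
\end{proof}

From now on, assume the second alternative and set $s=4g$. Summing
\eqref{eq:expose} gives
\begin{equation}\label{eq:sums}
\sum_S\tZ(S)\le2^{gD/4+1},\qquad\sum_{|S|>D}\tZ(S)\le2^{-gD/2}.
\end{equation}

\subsection{Comparing the Counts}

All quantities of Section~\ref{sec:safe} now refer to $w=w^*$. Let $N_w$ be
the number of seeds that $G^f$ maps to $w$. Let $|m_u|$ be the total mass of
all $u$-terms, so that $V_u(e)\le|m_u|$.

\begin{lemma}[Comparison]\label{lem:compare}
With probability $1-o(1)$, all $t_y\le g$, all planted pairs are true, and the
following hold for every planted $u$ and all
$I\subseteq\Pi\subseteq\lab(e^*)-u$ with $|\Pi|\le2p$.
\begin{enumerate}
\item[(C1)] For $y\in I$, the sum of $Z(\Pi,I;x,y)$ over the listed,
unplanted pairs $(x,y)$ is at most $2^\xi q(y)Z(\Pi,I)$.
\item[(C2)] $Z(\Pi,I)\le2^\xi\sum_{S\supseteq I}\tZ(\Pi,S)$.
\item[(C3)] If $|\Pi|\le p$ and $|S|\le D$, then
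$\tZ(\Pi,S)\le2^\xi Z(\Pi)$.
\item[(C4)] $q(u)|m_u|\le2^{2\xi}\sum_{S\ni u}\tT(S)$.
\item[(C5)] $N_{w^*}\ge2^{-\xi}\max_{|S|\le D}\tT(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that all $t_y\le g$ and all $\tau_i\le\lambda$.

\emph{(C1) and (C2).} Take expectations over the spare clocks. For (C1), only
those with label $y$ are needed, and the mean is at most $q(y)Z(\Pi,I)$. For
(C2), assign to a counted transcript the set $S$ consisting of $I$ and the
planted labels other than $u$ that it uses in unplanted pairs. The transcript
is $(S+u)$-consistent, and its pairs with labels in $S\setminus I$ are listed
with probability at most $q(S\setminus I)$. So the mean is at most
$\sum_{S\supseteq I}\tZ(\Pi,S)$. Markov's inequality and a union bound over at
most $r^2(2r+1)^{2p}$ choices prove both items.

For the other items we apply Fact~\ref{fact:bias} in the honest experiment.
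Each event $H_j$ includes that the world is typical and that the run is a
transcript. Each $a_j$ is set to zero when (T1) fails. The first moments come
from Fact~\ref{fact:moment}, and are at most $2^{\xi/2}$ by \eqref{eq:slack}.

\emph{(C3).} Let $j=(w,u,\Pi)$ with $|\Pi|\le p$, and let $H_j$ say that the
run outputs $w$ and contains $\Pi+u$. Let $\mathcal I_j$ consist of the
weights and the listed pairs with labels other than $u$. Given that a pair is
listed, its clock has density within a factor $1\pm2^{-\Omega(n)}$ of uniform
on $[0,K]$. So given the weights and listed pairs, if each input has at least
$(1-1/r)K$ listed pairs, a fully listed transcript is true with probability at
most $4K^{-r}$. Averaging over the listed pairs with label $u$, we may take
\[
b_j=4\cdot2^{-k}K^{-r}Z(\Pi),\qquad
a_j=2^{-k}K^{-r}\sum_{|S|\le D,\ u\notin S}Z(\Pi\cup S,S).
\]
Here $\sum_j\E a_j\le r(r+1)^{p+D}$. Use $A=2^{\xi-2}$ and
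$\tZ(\Pi,S)\le Z(\Pi\cup S,S)$.

\emph{(C4).} Let $j=(w,u)$, and let $H_j$ say that the run outputs $w$ and
contains $u$. Let $\mathcal I_j$ consist of the weights and the clocks with
labels other than $u$. Let $N_{w,u}$ count the transcripts with output $w$
that contain $u$ and whose other pairs are $\{u\}$-true. Take
\[
b_j=2^{-k}q(u)N_{w,u},\qquad a_j=2^{-k}q(u)|m_u|.
\]
Since $\E[\omega_u(x,y)\mid W]\le(1+1/r+2^{-\Omega(n)})W(y)$, we have
$\sum_j\E a_j\le3rK(rK+1)^{3p}$. Thus $|m_u|\le2^\xi N_{w^*,u}$ for all
planted $u$, with probability $1-o(1)$.

A transcript counted by $N_{w^*,u}$ is strongly $S$-consistent, where $S$
consists of $u$ and the planted labels that it uses in unplanted pairs. As in
(C2), the mean of $q(u)N_{w^*,u}$ over the spare clocks is at most
$\sum_{S\ni u}\tT(S)$. Markov's inequality gives (C4).

\emph{(C5).} Let $j=w$, let $H_j$ say that the run outputs $w$, and let
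$\mathcal I_j$ be the world. Take $b_j=2^{-k}N_w$ and
\[
a_j=2^{-k}\sum_{|S|\le D}q(S)\cdot\#\left\{e:\begin{array}{l}
e\text{ outputs }w,\ \lab(e)\supseteq S,\text{ and its pairs}\\
\text{with labels outside $S$ are $S$-true}\end{array}\right\}.
\]
Then $\sum_j\E a_j\le2(rK+1)^D$. Let $S$ maximize $\tT(S)$ subject to
$|S|\le D$. A strongly $S$-consistent transcript is counted in $a_{w^*}$
unless a spare clock at one of its queries is at most $\lambda$. This has
probability at most $r^2\lambda2^{-2g}$. So $2^ka_{w^*}\ge\tT(S)/2$ with
probability $1-o(1)$. Use $A=2^{\xi-1}$.
\end{proof}

\subsection{Honest Transcripts Are Admissible}

Fix a planted label $u$. Covering refers to $e^*$. Write
\[
M_\Pi=\max_{|S|\le D}\log\tZ(\Pi,S).
\]
Call $J\subseteq\lab(e^*)\setminus(\Pi+u)$ \emph{independent at $\Pi$} if no
$y\in J$ is covered by $\Pi\cup(J-y)$. Subsets of independent sets are
independent. A chain rule shows that an independent set either lowers $Z$
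sharply or lies in a near-maximizer.

\begin{lemma}[Independent labels are nearly tied]\label{lem:tied}
Assume \eqref{eq:expose} and the conclusions of Lemma~\ref{lem:compare}. Let
$|\Pi|\le p$ and $Z(\Pi)\ge2^{-n}$. Let $J$ be independent at $\Pi$, with
$1\le|J|\le D+1$ and $Z(\Pi\cup J)\ge2^{-\xi|J|}Z(\Pi)$. Then $M_\Pi$ is
finite, and some $S\supseteq J$ with $|S|\le D$ satisfies
\[
\log\tZ(\Pi,S)\ge M_\Pi-L|J|/2.
\]
In particular, $|J|\le D$.
\end{lemma}
\begin{proof}
Let $y\in I\subseteq J$, and apply \eqref{eq:unfake} to $\Pi\cup J$. The
planted pair with label $y$ is not verified by $\Pi\cup(J-y)$, and (C1) bounds
the other pairs. Hence
\[
Z(\Pi\cup J,I-y)\le2^{\xi+1}Z(\Pi\cup J,I).
\]
Chaining these inequalities gives
$Z(\Pi\cup J,J)\ge2^{-(2\xi+1)|J|}Z(\Pi)$. For $S\supseteq J$ we have
$\tZ(\Pi\cup J,S)=\tZ(\Pi,S)$, so (C2) gives
\[
\sum_{S\supseteq J}\tZ(\Pi,S)\ge2^{-\xi-(2\xi+1)|J|}Z(\Pi).
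\]
By \eqref{eq:sums}, sets larger than $D$ contribute less than half of the
right side. There are at most $(r+1)^D$ other sets. One of them therefore has
\[
\tZ(\Pi,S)\ge2^{-2\xi-(2\xi+1)|J|}Z(\Pi)\ge2^{M_\Pi-6\xi|J|},
\]
where the last step is (C3). Finally, $6\xi\le L/2$.
\end{proof}

Next we show that the random weights leave few near-ties. Hold the transcript
counts fixed. For a vector $t'$, let $S_\Pi(t')$ be the first set, in a fixed
order, that attains $M_\Pi$ when $t$ is replaced by $t'$.

For an integer $1\le\beta\le D$, call $A\subseteq\lab(e^*)-u$
\emph{$\beta$-decodable} if there is a sequence of at most $p$ planted labels
for which the following is possible. Starting from $A'=A$, repeatedly delete
$\beta$ elements of
\[
A'\cap S_\Pi(t+L\one_{A'})
\]
from $A'$, and end with $|A'|\le|A|/(2\ell)$. At each step $\Pi$ is a prefix
of the sequence, and the prefixes never get shorter.

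\begin{lemma}[Few sets are decodable]\label{lem:decode}
With probability $1-o(1)$, for all $u$ and $\beta$,
\[
\sum_{A\ \beta\text{-decodable},\ |A|\ge2\ell p}
\Bigl(\frac{\beta}{100D}\Bigr)^{|A|}<n^{-2}.
\]
\end{lemma}
\begin{proof}
Fix $u$, $\beta$, a size $a\ge2\ell p$, and a vector $t'$. We count the pairs
$(t,A)$ with $A$ decodable, $|A|=a$, and $t+L\one_A=t'$. Starting from $t'$,
one can replay the deletions, subtracting $L$ from each deleted coordinate. So
the following data determine $(t,A)$:
\begin{itemize}
\item the sequence of labels, with at most $(r+1)^p$ choices;
\item the order of prefix extensions and deletions, with at most $2^{p+a+1}$
choices;
\item each deleted set, as a subset of the current maximizer, with at most
$\binom D\beta^{a/\beta}\le(3D/\beta)^a$ choices in all;
\item the final set, with at most $(r+1)^{a/(2\ell)}\le2^a$ choices.
\end{itemize}
Since $(2r+2)^p\le2^a$, there are at most $2(24D/\beta)^a$ pairs. By
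\eqref{eq:geom}, each has $\Pr[t]=2^a\Pr[t']$. The expected sum in the
statement is thus at most $\sum_{a\ge2\ell p}2(0.48)^a\le2^{-p}$. Apply
Markov's inequality and a union bound over $u$ and $\beta$.
\end{proof}

\begin{lemma}[Admissibility]\label{lem:admissible}
Assume \eqref{eq:expose} and the conclusions of Lemmas~\ref{lem:compare}
and~\ref{lem:decode}. Then $e^*$ is admissible at every planted $u$.
\end{lemma}
\begin{proof}
Suppose $\emptyset$ is not winning. At any nonwinning $\Pi$ with
$|\Pi|\le p$, we have $Z(\Pi)\ge2^{-n}$. There is also a set $N$ of more than
$p$ uncovered labels such that $\Pi\cup\Pi'$ is nonwinning for every nonempty
$\Pi'\subseteq N$. We extend $\Pi$ in rounds until $|\Pi|>p$, and then find
too many decodable sets.

\emph{1. Rounds that lower $Z$.} If some $\Pi'\subseteq N$ with
$1\le|\Pi'|\le D+1$ has $Z(\Pi\cup\Pi')<2^{-\xi|\Pi'|}Z(\Pi)$, add it. By (C2)
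and \eqref{eq:sums}, $Z(\emptyset)\le2^{gD/4+n}$. Before the last round we
still have $Z\ge2^{-n}$. So these rounds add at most
$(gD/4+2n)/\xi+D+1\le p/2$ labels in total.

\emph{2. Covering rounds.} Otherwise, Lemma~\ref{lem:tied} shows that every
independent subset of $N$ has size at most $D$, and its conclusion applies to
every nonempty one.

A \emph{$\gamma$-sample} contains each element of $N$ independently with
probability $\gamma$. For $y\in N$, let $\gamma(y)$ be the least
$\gamma\in\{1,\frac12,\frac14,\dots\}$ such that $\Pi$ together with a
$\gamma$-sample covers $y$ with probability at least $1/2$. An empty sample
does not cover $y$, so $\gamma(y)\ge1/(2r)$. There are thus at most $2\ell$
possible values. Choose $\gamma$ such that $U=\{y:\gamma(y)=\gamma\}$ has size
at least $|N|/(2\ell)$.

For a $\gamma$-sample $\Pi'$, let $Y$ be the part of $U$ covered by
$\Pi\cup\Pi'$. Then
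\[
\E\Bigl[|Y|-\frac{|\Pi'|}{8\ell\gamma}\Bigr]
\ge\frac{|N|}{4\ell}-\frac{|N|}{8\ell}\ge\frac p{8\ell}.
\]
Fix an outcome that attains this bound, and add $\Pi'$. It is nonempty, and
\begin{equation}\label{eq:round}
|Y|\ge p/(8\ell),\qquad|\Pi'|\le8\ell\gamma|Y|.
\end{equation}

For a $(\gamma/2)$-sample $Q$, let $J(Q)$ consist of the $y\in Q\cap Y$ that
are not covered by $\Pi\cup(Q-y)$. Here $\Pi$ is the set at the start of the
round. Then $J(Q)$ is independent at $\Pi$, and minimality of $\gamma(y)$
gives
\begin{equation}\label{eq:J}
\gamma|Y|/4\le\E|J(Q)|\le D.
\end{equation}

\emph{3. A spread random set.} Covering rounds add more than $p/2$ labels. So
for some $\gamma$, the covering rounds with that value add at least
$p/(4\ell)$ labels. Index these rounds by $j$. Their sets $Y_j$ are disjoint,
because covered labels stay covered. By \eqref{eq:round},
$\sum_j\gamma|Y_j|\ge p/(32\ell^2)$. Put
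\[
\chi=1024\ell^3,\qquad\kappa=\frac{\gamma p}{64\ell},\qquad
\beta=\Bigl\lceil\frac\kappa{4\ell}\Bigr\rceil.
\]
By \eqref{eq:round} and \eqref{eq:J}, $\kappa\le\gamma|Y_j|/8\le D/2$, so
$\beta\le D$. The choice of $p$ gives $\chi\gamma\le\beta/(100D)\le1$.

Independently in each round $j$, give each label of that round's set $N$ at
most one of $\chi$ colors, each color having probability $\gamma/2$. Every
color class $Q$ is a $(\gamma/2)$-sample. Keep $J(Q)$ if it has at least
$\kappa$ elements, and let $A$ be the union of the kept sets. These sets are
disjoint, so
\[
\E|A|\ge\chi\sum_j\bigl(\gamma|Y_j|/4-\kappa\bigr)
\ge\chi\sum_j\gamma|Y_j|/8\ge4\ell p.
\]
Since $|A|\le r$, it follows that $\Pr[|A|\ge2\ell p]\ge n^{-2}$. A label of
$Y_j$ can enter $A$ only if it is colored in round $j$. Hence every fixed
$A_0$ satisfies
\begin{equation}\label{eq:spread}
\Pr[A=A_0]\le(\chi\gamma)^{|A_0|}\le\bigl(\beta/(100D)\bigr)^{|A_0|}.
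\end{equation}

\emph{4. Every outcome is decodable.} As the sequence, take the labels added
before the last round, in order. Process the kept sets in the order of their
rounds. Consider a kept set $J$, and let $\Pi$ be the set at the start of its
round.

Suppose $J'=A'\cap J$ has at least $2\beta-1$ elements. By
Lemma~\ref{lem:tied} applied to $J'$, replacing $t$ by $t+L\one_{A'}$ raises
$M_\Pi$ by at least $L|J'|/2$. It raises the value of a set $S$ by exactly
$L|A'\cap S|$. So the new maximizer contains at least
$\lceil|J'|/2\rceil\ge\beta$ elements of $A'$, and we can delete $\beta$ of
them.

Repeat until $|A'\cap J|\le2\beta-2<\kappa/(2\ell)\le|J|/(2\ell)$, and move to
the next kept set. At the end, $|A'|\le|A|/(2\ell)$. Thus $A$ is always
$\beta$-decodable. Summing \eqref{eq:spread} and using
Lemma~\ref{lem:decode} gives $\Pr[|A|\ge2\ell p]<n^{-2}$, a contradiction.
\end{proof}

\subsection{Proof of the Lower Bound}

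\begin{proof}[Proof of Proposition~\ref{prop:adv}]
By Lemma~\ref{lem:expose}, we may assume that with $s=4g$ the hypotheses of
Lemma~\ref{lem:admissible} hold with probability at least $0.99-o(1)$. Call
this event $\mathcal H$. Let
\[
M=\max_{1\le|S|\le D}\log\tT(S),
\]
which may be $-\infty$. On $\mathcal H$, (C4) and \eqref{eq:sums} give
\begin{equation}\label{eq:V}
q(u)V_u(e^*)\le2^{3\xi}\max_{S\ni u,\ |S|\le D}\tT(S)+2^{2\xi-gD/2}
\end{equation}
for every planted $u$.

\emph{Case 1: $\Pr[M<-L/2]\ge0.9$.} Take $\theta=1$ and $p_0=0$. If
$\mathcal H$ holds and $M<-L/2=-20\xi$, then \eqref{eq:V} gives
$V_u(e^*)\le b_u$ for all $u$. Hence $a(e^*,\emptyset)=1$, and the generator's
output is accepted with probability at least $0.88$. Only strings in the image
of $G^f$ are accepted, so a uniform string is accepted with probability at
most $1/2$.

\emph{Case 2: $\Pr[M\ge-L/2]>0.1$.} Fix the transcript counts. Let $i$ be the
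first index for which some $S\subseteq\{y_1,\dots,y_i\}$ with $y_i\in S$ and
$|S|\le D$ has $\log\tT(S)\ge-L/2$. Given the earlier coordinates of $t$, this
condition is a lower bound on $t_{y_i}$. By \eqref{eq:geom}, the bound is
exceeded by at least $L$ with conditional probability $1/2$. Therefore
$\Pr[M\ge L/2]\ge0.05$.

When $M$ is finite, let $P^*$ be the union of all sets $S$ with $|S|\le D$ and
$\log\tT(S)\ge M-L/2$. Otherwise let $P^*=\emptyset$. Given the other
coordinates, the event $y\in P^*$ is empty or has the form $t_y\ge z$ for an
integer $z\ge0$. If $t_y\ge z+L$, then $y$ belongs to every set attaining $M$.
At most $D$ labels have that property, so \eqref{eq:geom} gives
$\E|P^*|\le2D$. Thus $|P^*|\le p$ with probability $1-o(1)$.

So with probability at least $0.03$ we have $\mathcal H$, $|P^*|\le p$, and
$L/2\le M\le gD/4$. Since $gD=o(n^2)$, there is an integer $h\ge L/2-1$ such
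that these events hold together with $\lfloor M\rfloor=h$ with probability at
least $2n^{-2}$. Take $\theta=2^{h-2\xi}$ and $p_0=p$. On this event,
\eqref{eq:V} gives $V_u(e^*)\le b_u$ for all $u\notin P^*$, so
$a(e^*,P^*)=1$. Also $N_{w^*}\ge2^{h-\xi}$ by (C5).

Call a seed \emph{good} if its run is a transcript $e$ with $a(e,P)=1$ for
some $P$. In the honest experiment, with probability at least $n^{-2}$, the
seed is good and its output $w$ has $N_w\ge2^{h-\xi}$. Given the world and
$w$, the seed is uniform among the $N_w$ preimages. So the probability that it
is good while less than a $1/(2n^2)$ fraction of them are good is at most
$1/(2n^2)$. Hence, with probability at least $1/(2n^2)$, the output has at
least $2^{h-\xi}/(2n^2)\ge\theta$ good preimages, and $\alpha(w)=1$.

For uniform $w$, Facts~\ref{fact:typical} and~\ref{fact:moment} give
\[
\E\alpha(w)\le2^{-\Omega(n)}+(rK+1)^p/\theta\le2^{-\xi}.
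\]
The expected advantage is therefore at least
$1/(2n^2)-2^{-\xi}\ge2n^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sample $(f,\Dist)$ as in Proposition~\ref{prop:adv}. The advantage is at most
$1$ and has mean at least $2n^{-3}$, so it is at least $n^{-3}$ with
probability at least $n^{-3}$. By Proposition~\ref{prop:safe} and Markov's
inequality, the inversion probability exceeds $n^{-C}$ with probability
$O(n^{-5})$. Some outcome satisfies both requirements.
\end{proof}

\section{Consequences}

\begin{corollary}[Black-box pseudorandom generation]\label{cor:bb}
Every fully black-box construction of a pseudorandom generator from an
arbitrary one-way function on $n$ bits makes $\Omega(n^2/\log^8n)$ calls.
\end{corollary}
\begin{proof}
Apply Definition~\ref{def:bb} with $a=3$, and enlarge $C$ so that $k\le n^C$.
Theorem~\ref{thm:main} rules out $r\le cn^2/\log^8n$ at every large $n$.
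\end{proof}

Some definitions, including that of~\cite{HS12}, ask only that the reduction
succeed with non-negligible probability. If $r=o(n^2/\log^8n)$, then
Theorem~\ref{thm:main} applies with every sufficiently large constant $C$. For
each $n$, choose oracles that minimize the inversion probability subject to
having advantage at least $n^{-3}$. That probability is negligible, so these
constructions are ruled out as well.

Regular one-way functions need only $\widetilde O(n)$ calls~\cite{GKL93}. The
absence of regularity therefore costs a further factor of
$\widetilde\Omega(n)$. It remains open whether the true number of calls is
closer to $n^2$ or to $n^3$.

\end{document}
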